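\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rbar}{\bar{\rho}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\val}{\mathrm{val}}

\begin{document}
\title{Local Indecomposability in All Weights\\ for Almost All Hida Families of Taylor--Wiles Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
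\maketitle

\begin{abstract}
Fix a residual representation satisfying standard hypotheses, and consider its nearly ordinary Hilbert modular lifts with varying ramification at Taylor--Wiles primes. We prove that for a density one set of ramification types, every such lift is indecomposable at every prime above $p$, in all weights at once, provided that the level at $p$ is bounded. We also prove the analogue for conjugate self-dual representations of any rank.
\end{abstract}

Greenberg asked whether the $p$-adic Galois representation of an ordinary cusp form of weight at least two can split at $p$ when the form has no complex multiplication (\cite{GV04} Question 1). Coleman \cite{Co} arrived at an equivalent question about the operator $\theta^{k-1}$. Hida \cite{H13} and Zhao \cite{Zh} treated parallel weight two when the form has an attached abelian variety.

In higher weight the general results concern the generic member of a family. Ghate and Vatsal \cite{GV04} showed, under residual hypotheses, that a non-CM Hida family has only finitely many split classical members. See \cite{BGV} and \cite{Zh} for Hilbert modular forms. These theorems do not locate the exceptions. In a nearly ordinary family of several variables they confine them to a proper closed subscheme, which might contain infinitely many classical points. When the residual representation is itself split at $p$, the absence of exceptions is known in special situations: in the examples of \cite{GV11}, and for certain dihedral residual representations under conditions on class groups (\cite{CWE1}, \cite{DW}). For Siegel modular forms, Deo and Palvannan \cite{DP} have results conditional on pseudo-nullity of Selmer groups.

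We let the tame level vary, and show that almost all of the resulting families have no exception in any weight. Let $F$ be a totally real field and $p\geq7$. Let $f_0$ be a cuspidal Hilbert newform over $F$ which is nearly ordinary at all primes above $p$. All Hilbert modular forms in this paper have weights at least two and of the same parity. For a nearly ordinary form $f$ and $v\mid p$ one has (\cite{Wi}, \cite{H89})
$$\rho_f|_{G_v}\sim\begin{pmatrix}\psi_{1,v}&*\\0&\psi_{2,v}\end{pmatrix}.$$
Write $\rbar$ and $\bar\psi_{i,v}$ for the reductions of these objects when $f=f_0$. We assume:
\begin{enumerate}
\item[(H1)] $\rbar$ is absolutely irreducible on $G_{F(\zeta_p)}$;
\item[(H2)] $\bar\psi_{1,v}\neq\bar\psi_{2,v}$ for all $v\mid p$.
\end{enumerate}
The case of interest is that in which $\rbar$ splits at some prime above $p$. The form $f_0$ may have complex multiplication.

Let $S$ be any finite set of primes containing those above $p$ and those dividing the level of $f_0$. Let $\cQ$ be the set of Taylor--Wiles primes, that is, of primes $\fq\notin S$ such that $N\fq\equiv1\bmod p$ and $\rbar(\mathrm{Frob}_\fq)$ has distinct eigenvalues. We fix an ordering $\alpha_\fq,\beta_\fq$ of these eigenvalues. Let $\cF$ be the set of nearly ordinary newforms, of arbitrary weight, which are unramified outside $S\cup\cQ$ and have the same $\rbar$ and $\bar\psi_{i,v}$ as $f_0$.

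Let $\Delta_\fq$ be the largest quotient of $(\cO_F/\fq)^\times$ of $p$-power order. A \emph{type} is a collection $\chi=(\chi_\fq)_{\fq\in\cQ}$ of characters of the groups $\Delta_\fq$, almost all trivial. Its conductor $\mathfrak{c}(\chi)$ is the product of the primes in its support. For $f\in\cF$, the restriction $\rho_f|_{G_\fq}$ is the sum of two characters lifting $\alpha_\fq$ and $\beta_\fq$. Their ratio on inertia is $\chi_\fq^2$ for a unique $\chi_\fq$, and this defines the type of $f$. It is constant in a Hida family. We say that a set $\mathcal{E}$ of types has \emph{density zero} if both
\begin{equation}\label{density}
\lim_{X\to\infty}\frac{\#(\mathcal{E}\cap\mathcal{T}_X)}{\#\mathcal{T}_X}=0
\qquad\text{and}\qquad
\lim_{s\to1^+}\frac{\sum_{\chi\in\mathcal{E}}N\mathfrak{c}(\chi)^{-s}}{\sum_{\chi}N\mathfrak{c}(\chi)^{-s}}=0,
\end{equation}
where $\mathcal{T}_X$ is the set of types supported on primes of norm at most $X$.

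Finally, on inertia at $v\mid p$ the ratio $\psi_{1,v}/\psi_{2,v}$ is an algebraic character times a character of finite order. We say that $f$ has \emph{depth at most $b$} if none of these finite orders is divisible by $p^{b+1}$. Forms of level prime to $p$ have depth $0$, and a bound on the $p$-part of the level bounds the depth.

\begin{theorem}\label{thm1}
Assume {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}
\item Every type occurs for some form in $\cF$ with the same weight and depth as $f_0$. Up to twist, the number of Hida families of a given type is bounded independently of the type.
\item For each $b\geq0$ there is a set $\mathcal{E}_b$ of types, of density zero, with the following property. If $f\in\cF$ has type outside $\mathcal{E}_b$, depth at most $b$, and any weight, then $\rho_f|_{G_\fp}$ is indecomposable for every $\fp\mid p$.
\end{enumerate}
\end{theorem}

The set $\mathcal{E}_b$ does not depend on the weight. The weight need not be parallel, $p$ may ramify in $F$, and no local component is required to be square integrable. Theorem \ref{thm3} is the analogue for conjugate self-dual representations of $GL_m$ over a CM field.

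These results fall short of a full answer to Greenberg's question. They do not decide it for a given form of higher weight. The density is taken with $\rbar$ and $S$ fixed, and the exceptional set depends on $b$.

The proof has three steps.
\begin{enumerate}
\item Modulo $p$, splitting at $\fp$ has codimension $[F_\fp:\Q_p]$ in the local deformation space. With $g$ suitable Taylor--Wiles primes, this bounds the Hilbert function of the global split deformation ring by a polynomial of degree $g-1$.
\item That bound forces a relation among the $g$ diamond operators at these primes, whose order of vanishing is bounded independently of the primes. The relation holds modulo the maximal ideal of the weight algebra, so one relation serves for all weights.
\item Few tuples of $p$-power roots of unity satisfy such a relation, even approximately.
\end{enumerate}
The first step rests on the method of Taylor and Wiles \cite{TW} in Kisin's form \cite{Ki}. The split deformation ring was studied in \cite{GV11}, and its expected codimension is discussed in \cite{CWE2}. The use of Taylor--Wiles primes to spread automorphic points through a local deformation space is familiar from density theorems such as \cite{EP}. The third step is a uniform estimate in the spirit of Monsky \cite{Mo}.

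Section 1 contains the second and third steps. Sections 2 and 3 set up the deformation rings, and Section 4 counts the types that meet the split locus. The theorems and the application to Coleman's question are in Section 5.

\medskip
\noindent\textbf{Notations}: We put $d=[F:\Q]$ and $d_v=[F_v:\Q_p]$ for $v\mid p$. We write $G_v$ for a decomposition group and $\varepsilon$ for the cyclotomic character. We fix an isomorphism $\bar\Q_p\cong\mathbb{C}$ and normalize the valuation by $\val(p)=1$. For $\eta>0$ let
$$\fa_\eta=\{a\in\bar\Z_p:\val(a)\geq\eta\}.$$
The ring $\cO$ is the integer ring of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\FF$. We take it large enough that $\rho_{f_0}$ and its characters $\psi_{i,v}$ are defined over it, that its fraction field contains all conjugates of each $F_v$ with $v\mid p$, and that $\FF$ contains all eigenvalues of $\rbar$. A \emph{point} of a complete local $\cO$-algebra is a local $\cO$-homomorphism to the integer ring of a finite extension of $\Q_p$ in $\bar\Q_p$.

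\tableofcontents

\section{Power series at roots of unity}

Let $g\geq1$ and $\FF[[y]]=\FF[[y_1,\dots,y_g]]$, with maximal ideal $\fn$. The order of a power series is the least degree of a monomial occurring in it.

\begin{lemma}\label{fitting}
Given $g,r\geq1$ and $c>0$, there is an integer $D$ with the following property. Let $A$ be a complete Noetherian local $\FF[[y]]$-algebra with residue field $\FF$ such that
\begin{equation}\label{growth}
\dim_\FF A/\fn A\leq r,\qquad \dim_\FF A/\fm_A^N\leq cN^{g-1}\quad\text{for all }N\geq1.
\end{equation}
Then $A$ is finite over $\FF[[y]]$, and its zeroth Fitting ideal contains a series of order at most $D$.
\end{lemma}

\begin{proof}
By Nakayama's lemma $A$ is generated as a module by elements $e_1,\dots,e_r$. Also $\fm_A^r\subseteq\fn A$, so $\dim_\FF A/\fn^NA\leq c(rN)^{g-1}$. Choose $a\geq1$ with
$$\binom{a-1+g}{g}>c(r^2a)^{g-1}.$$
The left side is the dimension of the space of polynomials of degree less than $a$. Hence some nonzero polynomial $h$ of degree less than $a$ maps into $\fn^{ra}A$. We can then write $he_i=\sum_jb_{ij}e_j$ with $b_{ij}\in\fn^{ra}$. The determinant of $h\cdot1_r-(b_{ij})$ lies in the Fitting ideal and is congruent to $h^r$ modulo $\fn^{ra}$. Its order is therefore at most $D=r(a-1)$.
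\end{proof}

\begin{lemma}\label{substitution}
Given $\FF$, $g$ and $D$, there is an integer $\lambda\geq1$ with the following property. For each $H\in\FF[[y]]$ of order at most $D$ there are powers $u_1=1,u_2,\dots,u_g$ of $p$ such that $H(t^{u_1},\dots,t^{u_g})$ has order at most $\lambda$.
\end{lemma}

\begin{proof}
Order the monomials lexicographically, comparing first the exponent of $y_g$, then that of $y_{g-1}$, and so on. Let $y_1^{b_1}\cdots y_g^{b_g}$ be the least monomial of $H$. Choose successively powers $u_i$ of $p$ with $u_i>\sum_{j<i}b_ju_j$, starting with $u_1=1$. After the substitution, every other monomial of $H$ has degree greater than $\sum b_ju_j$. So $H(t^{u_1},\dots,t^{u_g})\neq0$.

The same $u_i$ give the same finite order on a neighbourhood of $H$. Since $\FF$ is finite, the set of series of order at most $D$ is compact, and finitely many such neighbourhoods cover it.
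\end{proof}

If $0<\eta\leq\val(\varpi)$, then $\bar\Z_p/\fa_\eta$ is an $\FF$-algebra.

\begin{proposition}\label{count}
Given $\FF,g,r,c$, there is a constant $C$ with the following property. Let $R$ be a complete Noetherian local $\FF[[y_1,\dots,y_g,z_1,\dots,z_h]]$-algebra with residue field $\FF$, where $h\geq0$ is arbitrary. Suppose that $A=R/(z_1,\dots,z_h)$ satisfies \eqref{growth}. Let $0<\eta\leq\val(\varpi)$, let $n_1,\dots,n_g\geq n$, and fix $\xi\in(\mu_{p^\infty})^h$. Call $\zeta\in\prod_i\mu_{p^{n_i}}$ exceptional if there is an $\FF$-algebra homomorphism
$$R\longrightarrow\bar\Z_p/\fa_\eta,\qquad y_i\mapsto\zeta_i-1,\quad z_j\mapsto\xi_j-1.$$
Then the proportion of exceptional $\zeta$ is at most $C/(\eta p^n)$.
\end{proposition}

\begin{proof}
Take $D$ and $\lambda$ from the two lemmas. The ring $R$ is finite over $\FF[[y,z]]$, and Fitting ideals commute with base change. So there is an $H(y,z)$ in the Fitting ideal of $R$ such that $H(y,0)$ has order at most $D$. It annihilates $R$. Lift it to $\tilde H\in\cO[[y,z]]$. The elements $\zeta_i-1$ and $\xi_j-1$ are nilpotent modulo $\fa_\eta$, so a homomorphism as in the statement acts on power series by evaluation. Hence every exceptional $\zeta$ satisfies
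$$\val\,\tilde H(\zeta-1,\xi-1)\geq\eta.$$

Choose $u_1,\dots,u_g$ for $H(y,0)$ by Lemma \ref{substitution}. Since $u_1=1$, the map $w\mapsto(w^{u_i})_i$ embeds $\mu_{p^n}$ in $\prod\mu_{p^{n_i}}$. We count the exceptional points in one coset $\{(\zeta_iw^{u_i})_i\}$ of this subgroup. Put
$$\phi(t)=\tilde H\bigl(\zeta_1(1+t)^{u_1}-1,\dots,\zeta_g(1+t)^{u_g}-1,\ \xi-1\bigr).$$
This series has coefficients in a finite extension of $\cO$. Its reduction is $H(t^{u_1},\dots,t^{u_g},0)$, because the $u_i$ are powers of $p$. By Weierstrass preparation, $\phi$ is a unit times a distinguished polynomial of degree at most $\lambda$. If $w$ gives an exceptional point, then $\val\,\phi(w-1)\geq\eta$. Hence $\val(w-1-a)\geq\eta/\lambda$ for some root $a$ of this polynomial.

Suppose that $w\neq w'$ satisfy this inequality for the same $a$, and that $w/w'$ has order $p^i$. Then
$$\frac{1}{p^{i-1}(p-1)}=\val(w-w')\geq\frac{\eta}{\lambda},$$
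so $p^i\leq2\lambda/\eta$. Each root thus accounts for at most $2\lambda/\eta$ values of $w$. A coset has $p^n$ elements, of which at most $2\lambda^2/\eta$ are exceptional. We take $C=2\lambda^2$.
\end{proof}

\section{Local deformation rings}

Put $\delta=\det\rho_{f_0}$. In Sections 2 to 4 all liftings have determinant $\delta$, and all coefficient rings are complete Noetherian local $\cO$-algebras with residue field $\FF$ unless we extend scalars explicitly.

For $v\in S$ prime to $p$, let $B_v$ be the universal framed deformation ring of $\rbar|_{G_v}$. It is flat of relative dimension $3$ over $\cO$. Indeed, without the condition on the determinant, the framed deformation ring in rank $m$ is flat of relative dimension $m^2$ (\cite{Sh} Theorem 2.5). Since $p$ is odd, twisting splits off the deformation ring of the determinant.

Now let $v\mid p$. A lifting of $\rbar|_{G_v}$ is \emph{nearly ordinary} if it preserves a direct summand of rank one on which $G_v$ acts by a lift $\psi_1$ of $\bar\psi_{1,v}$. By (H2) we can fix $\sigma_v\in G_v$ with $\bar\psi_{1,v}(\sigma_v)\neq\bar\psi_{2,v}(\sigma_v)$. By Hensel's lemma every lifting has a basis of eigenvectors of $\sigma_v$, which we order according to $\bar\psi_{1,v},\bar\psi_{2,v}$. The lifting is nearly ordinary exactly when it is upper triangular in this basis. So nearly ordinary liftings are represented by a quotient $B_v$ of the framed deformation ring.

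Let $J_v\subseteq B_v$ be the ideal generated by the upper right entries in this basis. Let $\Gamma_v$ be the maximal pro-$p$ quotient of the image of inertia in $G_v^{\mathrm{ab}}$, and put $\Lambda_v=\cO[[\Gamma_v]]$. The pro-$p$ part of $\psi_1$ makes $B_v$ a $\Lambda_v$-algebra.

\begin{lemma}\label{local}
Let $v\mid p$.
\begin{enumerate}
\item The ring $B_v/\fm_{\Lambda_v}B_v$ has dimension $3+d_v$. For each $\cO$-valued point $\kappa$ of $\Lambda_v$, the ring $B_v\otimes_{\Lambda_v,\kappa}\cO$ is flat over $\cO$.
\item The ring $B_v/(\fm_{\Lambda_v}B_v+J_v)$ is zero or has dimension $3$.
\item If the representation given by a point $x$ of $B_v$ is decomposable over $\bar\Q_p$, then $x(J_v)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\rbar(\sigma_v)$ is diagonal and that $\rbar|_{G_v}$ is upper triangular.

(1) A nearly ordinary lifting is, in a unique way, the conjugate of an upper triangular lifting by a lower unipotent matrix reducing to the identity. This matrix contributes one free variable. The character $\psi_1$ is parametrized by $\Lambda_v[[t]]$, where $t$ records an unramified twist. What remains is a cocycle with values in $\gamma=\psi_1^2\delta^{-1}$ lifting a given cocycle $\bar b$.

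For this last problem the relative tangent space is $Z^1(G_v,\bar\gamma)$, and the obstructions lie in $H^2(G_v,\bar\gamma)$. Let $h\in\{0,1\}$ be the dimension of the latter space. The Euler characteristic formula gives $\dim Z^1(G_v,\bar\gamma)=1+d_v+h$. So $B_v$ is the quotient of a power series ring over $\Lambda_v[[t]]$ in $2+d_v+h$ variables by $h$ relations. Both assertions follow if we show that, when $h=1$, the relation is nonzero modulo $\fm_{\Lambda_v}$.

Suppose not. Then $\bar\gamma=\bar\varepsilon$, and $B_v/\fm_{\Lambda_v}B_v$ is formally smooth over $\FF[[t]]$. For any $b\in Z^1(G_v,\bar\varepsilon)$, the cocycle $\bar b+\epsilon b$ over $\FF[\epsilon]/(\epsilon^2)$ then lifts to $\FF[\epsilon,t]/(\epsilon^2,t^2)$. The coefficient of $\epsilon$ in the lift is a cocycle with values in $\gamma$ modulo $t^2$ which lifts $b$. Hence the cup product of $b$ with a fixed nonzero unramified class in $H^1(G_v,\FF)$ is zero. As $b$ is arbitrary, this contradicts local Tate duality.

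(2) If $\rbar|_{G_v}$ is not split, then $J_v=B_v$. Otherwise the quotient parametrizes a pair of lines lifting the coordinate axes, together with the unramified twist $t$. It is a power series ring in three variables over $\FF$.

(3) Two distinct stable lines must be the two eigenlines of $\sigma_v$.
\end{proof}

\section{Global deformation rings and Taylor--Wiles primes}

Put $\Lambda=\widehat\bigotimes_{v\mid p}\Lambda_v$. For a finite set $Q\subset\cQ$, let $R_Q$ be the universal ring for deformations of $\rbar$ which are unramified outside $S\cup Q$ and nearly ordinary at each $v\mid p$. It is a $\Lambda$-algebra. The ideal generated by $J_\fp$ in $R_Q$ does not depend on the choice of a framing, and we again denote it by $J_\fp$.

For $\fq\in Q$, the universal deformation restricts to $G_\fq$ as a sum of two characters (\cite{DDT} Lemma 2.44). On inertia, the character lifting $\alpha_\fq$ gives a homomorphism $\Delta_\fq\to R_Q^\times$, and the other character gives its inverse. In this way each point of $R_Q$ has a type. Choose a generator of $\Delta_\fq$, and write its image as $1+y_\fq$. For $Q_0\subseteq Q$ we have
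\begin{equation}\label{control}
R_Q/(y_\fq:\fq\in Q\setminus Q_0)=R_{Q_0}.
\end{equation}

We use two results of Barnet-Lamb, Gee, Geraghty and Taylor, which build on work of Geraghty and Thorne. Let $L$ be a CM field, let $p\geq2(m+1)$, and assume $\zeta_p\notin L$. Consider the residual representation of an ordinary, regular algebraic, polarized cuspidal representation of $GL_m$ over $L$. Suppose that it is absolutely irreducible on $G_{L(\zeta_p)}$.
\begin{enumerate}
\item[(F)] (\cite{BLGGT} Theorem 2.4.2.) Fix an algebraic multiplier and compatible regular Hodge--Tate weights. Fix a finite set of places, split over the maximal totally real subfield, containing the places above $p$ and those where the cuspidal representation or the multiplier ramifies. Consider the polarized deformations which are unramified outside this set and are semistable and ordinary of the given weights above $p$. Their universal ring is finite over $\cO$.
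\item[(M)] (\cite{BLGGT} Theorem 2.4.1.) Every finitely ramified, regular algebraic, polarized lift which is ordinary above $p$ comes from an ordinary cuspidal representation. This also holds over a totally real field.
\end{enumerate}
The next two propositions are standard consequences, following the method of Khare and Wintenberger \cite{KW}. Let $\kappa_0$ be the point of $\Lambda$ given by $f_0$.

\begin{proposition}\label{finite}
The dimension $r=\dim_\FF R_\emptyset/\fm_\Lambda R_\emptyset$ is finite. For each $Q$, the ring $R_Q$ is generated by $r$ elements as a module over $\Lambda[\prod_{\fq\in Q}\Delta_\fq]$.
\end{proposition}

\begin{proof}
Let $R'$ be the reduced quotient of $R_\emptyset\otimes_{\Lambda,\kappa_0}\cO$. For the first assertion it suffices to show that $R'$ is finite over $\cO$.

Choose a solvable CM extension $L/F$ which is linearly disjoint from the field cut out by $\rbar$ and $\bar\varepsilon$. We can arrange that the places above $S$ split over the maximal totally real subfield of $L$, and that the characters $\psi_{i,v}$ of $f_0$ become crystalline over $L$. Since $GL_2=GSp_2$, a deformation with determinant $\delta$ restricts to a polarized deformation over $L$ with multiplier $\delta$ (\cite{BLGGT} Section 1.1).

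The rings $B_v\otimes_{\kappa_0}\cO$ are flat by Lemma \ref{local}, so their points are Zariski dense. These points become semistable and ordinary, with the weights of $f_0$, over $L$. We therefore obtain a homomorphism $R_L\to R'$, where $R_L$ is a ring as in (F).

Over $R'/\fm_{R_L}R'$ the universal deformation is constant on $G_L$, so it has finite image. Modulo any prime ideal its traces are sums of roots of unity of bounded order. The traces generate this ring topologically, so it has dimension zero. Hence $R'$ is finite over $R_L$, and so over $\cO$.

The second assertion follows from \eqref{control} and Nakayama's lemma.
\end{proof}

\begin{proposition}\label{exist}
For every type $\chi$ supported in $Q$, there is a point of $R_Q$ of type $\chi$ above $\kappa_0$. It comes from a nearly ordinary Hilbert newform.
\end{proposition}

\begin{proof}
Extend scalars to $\cO'=\cO[\chi]$, and impose the weight $\kappa_0$ and the type $\chi$. The local framed rings are then flat over $\cO'$, of relative dimension $3+d_v$ for $v\mid p$ and $3$ at the other primes of $S$. At $\fq\in Q$ the ring parametrizes two lines and an unramified twist, so it is formally smooth of relative dimension $3$.

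Since $\rbar$ is totally odd and satisfies (H1), the usual presentation (\cite{Gee} Proposition 3.24) shows that the global ring has Krull dimension at least $1+\sum_{v\mid p}d_v-d=1$. It is finite over $\cO'$ by Proposition \ref{finite}, so it has a point. This point is automorphic by (M).
\end{proof}

We now recall the choice of Taylor--Wiles primes. Let
$$W=H^1(G_{F,S},\ad^0\rbar(1)),$$
which is a finite group. For $w\in W$ and $n\geq1$, let $\cQ(w,n)$ be the set of $\fq\in\cQ$ such that $N\fq\equiv1\bmod p^n$ and, if $w\neq0$, the restriction of $w$ to $G_\fq$ is nonzero.

\begin{definition}
A \emph{detecting set of level $n$} is a set obtained by choosing one prime from $\cQ(w,n)$ for each $w\in W$, with repetitions allowed. It has between $1$ and $\#W$ elements.
\end{definition}

\begin{proposition}\label{tw}
\begin{enumerate}
\item Each $\cQ(w,n)$ contains a set of primes of positive Dirichlet density.
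\item Let $Q_0$ be a detecting set with $g$ elements, and put $j=4\#S-1$. Adding a framing at each prime of $S$ turns $R_{Q_0}$ into $R_{Q_0}[[t_1,\dots,t_j]]$. This ring is topologically generated over $\widehat\bigotimes_{v\in S}B_v$ by $g-d+\#S-1$ elements.
\end{enumerate}
\end{proposition}

This is the Taylor--Wiles--Kisin construction, valid under (H1) for $p\geq7$. See \cite{Ki} Proposition 3.2.5, or \cite{Gee} Propositions 3.24 and 5.10. Part (1) is the Chebotarev argument in those proofs. Part (2) is their count of generators, which applies because $W\to\bigoplus_{\fq\in Q_0}H^1(G_\fq,\ad^0\rbar(1))$ is injective, so that the dual Selmer group vanishes.

\section{The split locus}

Fix $\eta$ with $0<\eta\leq\val(\varpi)$.

\begin{definition}
A type $\chi$ supported in $Q$ is \emph{$\eta$-exceptional} if there are a prime $\fp\mid p$ and a point $x$ of $R_Q$ of type $\chi$ such that
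$$x(\fm_\Lambda)\subseteq\fa_\eta\qquad\text{and}\qquad x(J_\fp)\subseteq\fa_\eta.$$
\end{definition}

By \eqref{control} this does not depend on $Q$. The first condition places the weight in a closed disc of radius $p^{-\eta}$. The second says that the representation splits at $\fp$ modulo $\fa_\eta$.

\begin{lemma}\label{hilbert}
There is a constant $c$ with the following property. Let $Q_0$ be a detecting set of any level, with $g$ elements, and let $\fp\mid p$. Then $A=R_{Q_0}/(\fm_\Lambda R_{Q_0}+J_\fp)$ is zero, or satisfies $\dim_\FF A/\fm_A^N\leq cN^{g-1}$ for all $N\geq1$.
\end{lemma}

\begin{proof}
Suppose $A\neq0$. Define $\bar B_v$ to be $B_v/\varpi$ for $v\nmid p$, to be $B_v/\fm_{\Lambda_v}B_v$ for $v\mid p$ with $v\neq\fp$, and to be $B_\fp/(\fm_{\Lambda_\fp}B_\fp+J_\fp)$ for $v=\fp$. Let $B$ be the power series ring over $\widehat\bigotimes_{v\in S}\bar B_v$ in $g-d+\#S-1$ variables. By Proposition \ref{tw}, the ring $A[[t_1,\dots,t_j]]$ is a quotient of $B$. By Section 2,
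$$\dim B=(3\#S+d-d_\fp)+(g-d+\#S-1)=g+j-d_\fp\leq g+j-1.$$
The quotient of $A[[t_1,\dots,t_j]]$ by $\fm_A^N$ and $(t_1,\dots,t_j)^N$ is a quotient of $B/\fm_B^{2N}$. Therefore
$$\binom{N-1+j}{j}\dim_\FF A/\fm_A^N\ \leq\ \dim_\FF B/\fm_B^{2N}\ \leq\ c_BN^{g+j-1}.$$
The ring $B$ depends only on $g$ and $\fp$, and not on the primes in $Q_0$. There are finitely many pairs $(g,\fp)$, so the lemma follows.
\end{proof}

\begin{proposition}\label{key}
There is a constant $C$, independent of $n$ and $\eta$, with the following property. Let $Q_0$ be a detecting set of level $n$. Fix arbitrarily the components $\chi_\fq$ of a type for $\fq\notin Q_0$. Then the proportion of the tuples $(\chi_\fq)_{\fq\in Q_0}$ for which $\chi$ is $\eta$-exceptional is at most $C/(\eta p^n)$.
\end{proposition}

\begin{proof}
Let $Q$ be the union of $Q_0$ and the support of the fixed components. For $\fp\mid p$ put $R=R_Q/(\fm_\Lambda R_Q+J_\fp)$. If $R=0$, then $\fp$ contributes no exceptional type.

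Otherwise we apply Proposition \ref{count}. The variables $y_i$ are the $y_\fq$ with $\fq\in Q_0$, and the variables $z_j$ are the other $y_\fq$. By \eqref{control}, $R/(z)$ is the ring $A$ of Lemma \ref{hilbert}, and $A/\fn A$ is a quotient of $R_\emptyset/\fm_\Lambda R_\emptyset$. So \eqref{growth} holds with the constants $r$ and $c$ of Proposition \ref{finite} and Lemma \ref{hilbert}.

For $\fq\in Q_0$, evaluation at the chosen generator identifies the characters of $\Delta_\fq$ with $\mu_{p^{n_\fq}}$, where $n_\fq\geq n$. A point which makes $\chi$ exceptional at $\fp$ induces a homomorphism $R\to\bar\Z_p/\fa_\eta$ of the kind counted in Proposition \ref{count}. We sum the resulting bounds over $\fp$, and take the largest constant over $g\leq\#W$.
\end{proof}

\section{The main theorem and its applications}

\begin{theorem}\label{thm2}
Assume {\rm(H1)} and {\rm(H2)}. For each $\eta$ with $0<\eta\leq\val(\varpi)$, the set of $\eta$-exceptional types has density zero.
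\end{theorem}

\begin{proof}
Fix $n$. By Proposition \ref{tw} there is a detecting set $Q_0$ of level $n$. Let $X$ exceed the norms of its primes. Apply Proposition \ref{key} for each choice of the components outside $Q_0$. It shows that the proportion of exceptional types in $\mathcal{T}_X$ is at most $C/(\eta p^n)$. Since $n$ is arbitrary, the first limit in \eqref{density} is zero.

For the second limit, we have
$$\sum_\chi N\mathfrak{c}(\chi)^{-s}=\prod_{\fq\in\cQ}\bigl(1+(\#\Delta_\fq-1)N\fq^{-s}\bigr).$$
This converges for $s>1$. Indeed, at most $d$ primes have a given norm, so
$$\sum_{\fq\in\cQ}\#\Delta_\fq\,N\fq^{-s}\leq d\sum_{a\geq1}\sum_{l\geq1}p^a(lp^a)^{-s}<\infty.$$
Give each type a probability proportional to $N\mathfrak{c}(\chi)^{-s}$. The components $\chi_\fq$ are then independent. Given the support, the components in it are independent and uniformly distributed among the nontrivial characters.

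The probability that the support misses $\cQ(w,n)$ is at most
$$\prod_{\fq\in\cQ(w,n)}(1+N\fq^{-s})^{-1}.$$
By Proposition \ref{tw} this tends to zero as $s\to1^+$. As $W$ is finite, the support contains a detecting set of level $n$ with probability tending to one.

For each such support, choose a detecting set $Q_0$ inside it. Condition on the support and on the components outside $Q_0$. At least half of the characters of each $\Delta_\fq$ are nontrivial. So by Proposition \ref{key}, the conditional probability that $\chi$ is exceptional is at most $2^{\#W}C/(\eta p^n)$. This number bounds the upper limit of the second ratio in \eqref{density}, and $n$ is arbitrary.
\end{proof}

\subsection{Hilbert modular forms}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $f\in\cF$. The character $\delta^{-1}\det\rho_f$ has trivial reduction. Since $p$ is odd, it has a unique square root $\tau$ with trivial reduction. The twist $\rho_f\otimes\tau^{-1}$ has determinant $\delta$, and it defines a point $x_f$ of some $R_Q$. This point has the same type as $f$. Twisting does not affect decomposability or the ratios $\psi_{1,v}/\psi_{2,v}$.

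(1) The first assertion is Proposition \ref{exist}. For the second, take finitely many Hida families of type $\chi$, distinct up to twist. Let $\cO'\supseteq\cO[\chi]$ be a finite extension over which they, and the components of $\mathrm{Spec}\,\Lambda$, are defined. Once the determinant is normalized, they give distinct irreducible components of the type $\chi$ quotient of $R_Q\otimes_\cO\cO'$. Each dominates a component of $\mathrm{Spec}(\Lambda\otimes_\cO\cO')$. By Proposition \ref{finite}, at most $r$ of them lie over any one component. The number of components of $\mathrm{Spec}(\Lambda\otimes_\cO\cO')$ is the order of the torsion subgroup of $\prod_v\Gamma_v$, which does not depend on $\chi$.

(2) Let $\eta$ be the valuation of a uniformizer of $E_b=\mathrm{Frac}(\cO)(\mu_{p^b})$. Let $\mathcal{E}_b$ be the set of $\eta$-exceptional types. It has density zero by Theorem \ref{thm2}.

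Suppose that $f$ has depth at most $b$. For the point $x_f$ we have $\psi_1^2=\delta\,\psi_{1,v}/\psi_{2,v}$ at each $v\mid p$. Algebraic characters of $\cO_{F_v}^\times$ take values in $\cO$, whatever the weight. So the pro-$p$ part of $\psi_1^2$ maps $\Gamma_v$ into the principal units of $E_b$. The same holds for $\psi_1$, because $p$ is odd. Hence $x_f(\fm_\Lambda)\subseteq\fa_\eta$.

If $\rho_f|_{G_\fp}$ is decomposable, then also $x_f(J_\fp)=0$ by Lemma \ref{local}. The type of $f$ then lies in $\mathcal{E}_b$.
\end{proof}

\subsection{Conjugate self-dual representations of any rank}

Let $L$ be a CM field with maximal totally real subfield $F$. Let $m\geq2$ and $p\geq2(m+1)$, and assume $\zeta_p\notin L$. Let $\Pi_0$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_m$ over $L$ which is ordinary at all places above $p$, in the sense of \cite{BLGGT} Section 2.1. Let $S$ be a finite set of primes of $F$, all split in $L$, containing those above $p$ and those below the ramified places of $\Pi_0$. For each prime $v$ of $F$ split in $L$ we choose a prime of $L$ above it, and we write $G_v$ for its decomposition group.

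We choose $\cO$ for $\Pi_0$ as we did for $f_0$. The residual representation $\rbar$ of $\Pi_0$ extends to a homomorphism $\bar r:G_F\to\mathcal{G}_m(\FF)$, where $\mathcal{G}_m$ is the group of \cite{CHT} Section 2.1. By \cite{BC} its multiplier sends every complex conjugation to $-1$. For $v\mid p$, let $\bar\psi_{1,v},\dots,\bar\psi_{m,v}$ be the reductions of the characters of the ordinary flag, in order. We assume:
\begin{enumerate}
\item[(U1)] $\rbar$ is absolutely irreducible on $G_{L(\zeta_p)}$, and $\bar r(G_{F(\zeta_p)})$ is big in the sense of \cite{CHT} Definition 2.5.1;
\item[(U2)] $\bar\psi_{i,v}/\bar\psi_{j,v}\notin\{1,\bar\varepsilon\}$ for all $i\neq j$ and all $v\mid p$.
\end{enumerate}

Consider the pairs $(\fq,\alpha)$, where $\fq\notin S$ splits in $L$, $N\fq\equiv1\bmod p$, and $\alpha$ is a simple root of the characteristic polynomial of $\rbar(\mathrm{Frob}_\fq)$. A type is now a finitely supported collection of characters $\chi_{\fq,\alpha}$ of $\Delta_\fq$. A lift of $\rbar$ has type $\chi$ if it satisfies two conditions:
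\begin{itemize}
\item it is unramified away from $S$ and from the primes $\fq$ in the support of $\chi$;
\item at each such $\fq$ it is the sum of an unramified representation and of characters lifting the simple roots $\alpha$, with restrictions $\chi_{\fq,\alpha}$ to inertia.
\end{itemize}
Let $\cF(\chi)$ be the set of ordinary, regular algebraic, conjugate self-dual cuspidal representations $\Pi$ which have the same $\rbar$ and $\bar\psi_{i,v}$ as $\Pi_0$ and whose Galois representation $\rho_\Pi$ has type $\chi$. On inertia, each character of the ordinary flag of $\rho_\Pi$ is an algebraic character times one of finite order. We say that $\Pi$ has depth at most $b$ if none of these orders is divisible by $p^{b+1}$.

\begin{theorem}\label{thm3}
Assume {\rm(U1)} and {\rm(U2)}. Each $\cF(\chi)$ contains a representation with the weight and depth of $\Pi_0$. For each $b\geq0$, the proportion of types in $\mathcal{T}_X$ with the following property tends to one as $X\to\infty$. For every $\Pi\in\cF(\chi)$ of depth at most $b$ and any weight, and every $v\mid p$, all $m-1$ extensions between consecutive characters of the ordinary flag of $\rho_\Pi|_{G_v}$ are nonsplit. In particular, $\rho_\Pi|_{G_v}$ is indecomposable.
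\end{theorem}

\begin{proof}
We verify the hypotheses of Proposition \ref{count} in this setting. Put $\nu=m(m-1)/2$.

\emph{Local rings.} For $v\in S$ prime to $p$ we take the full framed deformation ring $B_v$, which is flat of relative dimension $m^2$.

Let $v\mid p$. As the $\bar\psi_{i,v}$ are distinct, a lifting has at most one stable flag lifting the residual flag. The liftings which have one are represented by a quotient $B_v$ of the framed deformation ring (compare \cite{CHT} Section 2.4.2). It is an algebra over $\Lambda_v=\cO[[\Gamma_v^m]]$. By (U2), for $i<j$ we have
$$H^2(G_v,\bar\psi_{i,v}/\bar\psi_{j,v})=0,\qquad \dim Z^1(G_v,\bar\psi_{i,v}/\bar\psi_{j,v})=1+d_v.$$
We lift first the flag, then the $m$ unramified twists, and then the entries above the diagonal, one superdiagonal at a time. No obstruction occurs. So $B_v$ is formally smooth over $\Lambda_v$ of relative dimension
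$$\nu+m+\nu(1+d_v)=m^2+\nu d_v.$$

For $1\leq i<m$, apply the construction of Section 2 to the rank two subquotient with residual characters $\bar\psi_{i,v},\bar\psi_{i+1,v}$. This gives an ideal $J_{v,i}\subseteq B_v$ which vanishes at every point where that subquotient splits. Suppose that $J_{v,i}$ is proper. Liftings over $B_v/J_{v,i}$ can be conjugated into the group of upper triangular matrices whose $(i,i+1)$ entry is zero. In the count above we then gain one conjugation variable and lose one space of cocycles. So the tangent space of $B_v/(\fm_{\Lambda_v}B_v+J_{v,i})$, and hence this ring, has dimension at most $m^2+\nu d_v-d_v$.

\emph{Global rings.} For a finite set $Q$ of pairs $(\fq,\alpha)$, let $R_Q$ be the universal ring for deformations of $\bar r$ with the multiplier of $\Pi_0$ and the conditions $B_v$ at $S$. Outside $S$ we allow ramification only on direct summands of rank one belonging to the pairs in $Q$. Then \eqref{control} holds.

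Let $\kappa_0$ be the weight of $\Pi_0$. The rings $B_v\otimes_{\kappa_0}\cO$ are smooth, and their points become semistable and ordinary after a fixed solvable base change. So (F) and the finiteness of restriction maps (\cite{BLGGT} Lemma 1.2.3) show, as in Proposition \ref{finite}, that $r=\dim_\FF R_\emptyset/\fm_\Lambda R_\emptyset$ is finite.

The framed ring of a given type at $\fq$ is formally smooth of relative dimension $m^2$. By \cite{CHT} Corollary 2.2.12, the global ring of weight $\kappa_0$ and type $\chi$ has dimension at least $1+\sum_{v\mid p}\nu d_v-\nu d=1$. It is finite over $\cO$, so it has a point, which is automorphic by (M). This proves the first assertion.

\emph{Taylor--Wiles primes.} By \cite{CHT} Proposition 2.5.9 there is an integer $g\geq1$ with the following property. For every $n$ there is a set $Q_0$ of $g$ pairs $(\fq,\alpha)$, with $N\fq\equiv1\bmod p^n$, such that the framed ring $R_{Q_0}[[t_1,\dots,t_j]]$ is topologically generated over $\widehat\bigotimes_{v\in S}B_v$ by $g-\nu d$ elements. Here $j=m^2\#S$.

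Put $A=R_{Q_0}/(\fm_\Lambda R_{Q_0}+J_{\fp,i})$, and suppose $A\neq0$. Then $A[[t_1,\dots,t_j]]$ is a quotient of a ring which does not depend on $Q_0$ and has dimension at most
$$(m^2\#S+\nu d-d_\fp)+(g-\nu d)\leq g+j-1.$$
The proof of Lemma \ref{hilbert} now gives \eqref{growth}, with $r$ and $c$ independent of $n$.

\emph{Conclusion.} Define $\eta$ from $b$ as in the proof of Theorem \ref{thm1}. Let $\Pi\in\cF(\chi)$ have depth at most $b$, and suppose that its $i$-th extension splits at $\fp$. It gives a point $x$ of type $\chi$ with $x(\fm_\Lambda)\subseteq\fa_\eta$ and $x(J_{\fp,i})=0$. Apply Proposition \ref{count} as in the proof of Proposition \ref{key}, and sum over $\fp$ and $i$. Once $X$ exceeds the norms of the primes of $Q_0$, the proportion of such $\chi$ in $\mathcal{T}_X$ is at most $C/(\eta p^n)$, with $C$ independent of $n$. So this proportion tends to zero.

Finally, suppose $\rho_\Pi|_{G_v}=V'\oplus V''$ with both summands nonzero. They have no common constituent, so each step of the flag is the sum of its intersections with $V'$ and $V''$. Some two consecutive characters lie in different summands, and the extension between them splits. This proves the last assertion.
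\end{proof}

\subsection{Coleman's question}

We return to Theorem \ref{thm1} with $F=\Q$. An ordinary newform $f$ of weight $k\geq2$ and level prime to $p$ has a $p$-stabilization $f^{\mathrm{crit}}$ of slope $k-1$. Coleman showed that $f^{\mathrm{crit}}$ is the image under $\theta^{k-1}$ of an overconvergent form of weight $2-k$ when $f$ has complex multiplication. He asked whether there are other examples (\cite{Co} Section 7).

\begin{proposition}
Let $F=\Q$ and assume {\rm(H1)} and {\rm(H2)}. For all types $\chi$ outside a set of density zero, the following holds. If $f\in\cF$ is an ordinary newform of type $\chi$, of level prime to $p$, and of any weight $k\geq2$, then $f^{\mathrm{crit}}$ is not in the image of $\theta^{k-1}$.
\end{proposition}

\begin{proof}
By \cite{BE} Theorem 1.1.3, the form $f^{\mathrm{crit}}$ lies in the image of $\theta^{k-1}$ if and only if $\rho_f|_{G_p}$ is decomposable. Since $f$ has depth $0$, Theorem \ref{thm1} excludes this for $\chi\notin\mathcal{E}_0$.
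\end{proof}

\begin{thebibliography}{BLGGT}

\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

\bibitem[BE]{BE} C. Breuil and M. Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $GL_2(\Q_p)$ et compatibilit\'e local-global}, Ast\'erisque 331 (2010).

\bibitem[BGV]{BGV} B. Balasubramanyam, E. Ghate and V. Vatsal, \emph{On local Galois representations associated to ordinary Hilbert modular forms}, Manuscripta Math. 142 (2013).

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Co]{Co} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).

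\bibitem[CWE1]{CWE1} F. Castella and C. Wang-Erickson, \emph{Class groups and local indecomposability for non-CM forms}, with an appendix by H. Hida, arXiv:1807.02499. Correction in \cite{CWE2}, Section 9.

\bibitem[CWE2]{CWE2} F. Castella and C. Wang-Erickson, \emph{Critical $\Lambda$-adic modular forms and bi-ordinary complexes}, arXiv:2406.08460.

\bibitem[DDT]{DDT} H. Darmon, F. Diamond and R. Taylor, \emph{Fermat's last theorem}, Current Developments in Mathematics 1995, International Press.

\bibitem[DP]{DP} S. V. Deo and B. Palvannan, \emph{On local characterizations of Hida families of Siegel modular forms}, arXiv:2602.20737.

\bibitem[DW]{DW} S. V. Deo and G. Wiese, \emph{Dihedral universal deformations}, arXiv:1805.05438.

\bibitem[EP]{EP} M. Emerton and V. Pa\v{s}k\={u}nas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

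\bibitem[Gee]{Gee} T. Gee, \emph{Modularity lifting theorems}, Essential Number Theory 1 (2022).

\bibitem[GV04]{GV04} E. Ghate and V. Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic representations}, Ann. Inst. Fourier 54 (2004).

\bibitem[GV11]{GV11} E. Ghate and V. Vatsal, \emph{Locally indecomposable Galois representations}, Canad. J. Math. 63 (2011).

\bibitem[H89]{H89} H. Hida, \emph{Nearly ordinary Hecke algebras and Galois representations of several variables}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem[H13]{H13} H. Hida, \emph{Local indecomposability of Tate modules of non-CM abelian varieties with real multiplication}, J. Amer. Math. Soc. 26 (2013), 853--877.

\bibitem[Ki]{Ki} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).

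\bibitem[Mo]{Mo} P. Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981).

\bibitem[Sh]{Sh} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).

\bibitem[TW]{TW} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem[Wi]{Wi} A. Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).

\bibitem[Zh]{Zh} B. Zhao, \emph{Local indecomposability of Hilbert modular Galois representations}, Ann. Inst. Fourier 64 (2014), 1521--1560; arXiv:1204.4007.

\end{thebibliography}

\end{document}
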